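\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cU{\mathcal{U}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[A Brill--Noether theorem for Fano and toric varieties]{A Brill--Noether theorem for maps from general curves to Fano and toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

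\begin{abstract}
We show that every smooth variety $X$ of Fano type has a projective embedding in which non-degenerate maps from a general curve to $X$ move in families of the expected dimension, in all genera and degrees. When $X$ is toric or rational homogeneous, every such map is unobstructed, which is the analogue of the Gieseker--Petri theorem. This gives a Brill--Noether theorem for toric varieties of arbitrary dimension, as asked for by Cela and Lian. The proof uses foliations and hyperbolic surfaces of large systole in place of degeneration.
\end{abstract}

\maketitle

\section{Introduction}

In 1874, Brill and Noether predicted by a parameter count the dimension of the variety $G^r_d(C)$ of linear series on a general curve $C$ of genus $g$. Their prediction was confirmed by Griffiths and Harris \cite{GH}, and Gieseker \cite{Gi} went on to show that $G^r_d(C)$ is smooth. In the language of maps, these theorems say that
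$$H^1(C,f^*T_{\bP^r})=0$$
for every $f\colon C\to \bP^r$ which is \emph{non-degenerate}, that is, whose image lies in no hyperplane.

We consider the same problem with $\bP^r$ replaced by a smooth complex projective variety $X$ of dimension $r\geq 1$. Each component of the space $\Mor_\beta(C,X)$ of maps of class $\beta$ has dimension at least
\begin{equation}\label{expdim}
\chi(C,f^*T_X)=-K_X\cdot\beta-r(g-1).
\end{equation}
The space is smooth of this dimension at $f$ when $f$ is \emph{unobstructed}, that is, when $H^1(C,f^*T_X)=0$. The counts of maps to $\bP^r$ with incidence conditions by Farkas--Lian \cite{FL} and Lian \cite{Li1} rest on the classical theorems. Finding a substitute for other targets is a main step in the program of Cela and Lian \cite{CL2} for extending these counts. They settled the case of surfaces, and asked whether a Brill--Noether theorem holds for toric varieties of any dimension \cite[Question 1.5]{CL1}.

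Recall that $X$ is of \emph{Fano type} if there is an effective $\bQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. Fano varieties and projective toric varieties are of Fano type. Our main result is that the classical dimension statement holds for all such varieties, once they are suitably embedded.

\begin{thm}\label{thm_fano}
Let $X$ be a smooth variety of Fano type. There is an embedding $X\subseteq \bP^N$ with the following property. For every $g\geq 0$, every class $\beta$, and a general curve $C$ of genus $g$, each irreducible component of $\Mor_\beta(C,X)$ containing a non-degenerate map has unobstructed general member. In particular, it is generically smooth of dimension $-K_X\cdot\beta-r(g-1)$.
\end{thm}

The embedding depends on neither $g$ nor $\beta$. Thus every failure of the parameter count is accounted for by a single bounded family of hypersurfaces in $X$. For two classes of targets we obtain smoothness everywhere.

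\begin{thm}\label{thm_petri}
Let $X$ be a smooth projective toric variety or a rational homogeneous space $G/P$. There is an embedding $X\subseteq \bP^N$ such that, for every $g\geq 0$, every $\beta$, and a general curve $C$ of genus $g$, all non-degenerate maps $f\colon C\to X$ of class $\beta$ satisfy
$$H^1(C,f^*T_X)=0.$$
\end{thm}

The delicate range of Brill--Noether theory is the one in which the degree is comparable to the genus. In this range no hypothesis on $X$ is needed.

\begin{thm}\label{thm_all}
Let $X$ be any smooth projective variety, $H$ a very ample divisor, and $A>0$. There is an integer $D$ such that, for every $g\geq 0$ and a general curve $C$ of genus $g$, each obstructed map $C\to X$ of $H$-degree at most $A(g+1)$ has image in a member of $|DH|$.
\end{thm}

The degree hypothesis cannot be dropped, even for rational surfaces; see \S\ref{sec_limits}. In \S\ref{sec_apps} we deduce from Theorem \ref{thm_fano} the analogue of the inequality $\rho(g,r,d)\geq 0$. We also show there that the counting problem of \cite{FL} is well posed for $X$ as soon as the number of points exceeds a constant independent of $g$.

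Our embeddings are not explicit, and we do not classify the exceptional subvarieties. In particular, for $\bP^r$ our argument gives the classical theorems only after a Veronese re-embedding. The condition of non-degeneracy remains mild: by the Maximal Rank Theorem \cite{La}, for fixed $r$ and $D$ the general Brill--Noether curve in $\bP^r$ lies on a hypersurface of degree $D$ for only finitely many pairs $(g,d)$.

\vskip 4pt

The proofs go as follows. By Serre duality, a family of obstructed maps carries a twisted $1$-form $\theta$ on its universal curve. In \S\ref{sec_iso} we find a subfamily on which $\theta$ vanishes identically, so that its curves sweep out a proper subvariety of $X$. When $g$ is large, this subfamily has codimension at most $4g/3$. The obstruction to constructing it is a skew form on a vector bundle of bounded rank, which we control by passing to a curve of large injectivity radius. The subfamily still has at least $3g/2$ moduli. In \S\ref{sec_bound} we show that curves with this many moduli, and of degree at most a constant times $g$, lie in bounded subvarieties of the variety they sweep out. This proves Theorems \ref{thm_petri} and \ref{thm_all}. In \S\ref{sec_fano} we use weak positivity to remove the degree bound when $X$ is of Fano type.

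\vskip 4pt

\noindent\textbf{Relation to other work.} Apart from projective spaces and surfaces, the expected dimension was known for the blow-up of $\bP^r$ along a linear subspace, by a theorem of Farkas \cite{Fa}; see \cite{CL2}. The complementary question of the existence of unobstructed maps has been answered for these blow-ups in \cite{CL3} and for quadrics in \cite{Li2}. For a fixed curve and a Fano target, Lehmann--Riedl--Tanimoto \cite{LRT} describe the components of non-free maps by means of Fujita invariants; see also \cite{JLR}. Those results apply above a degree threshold depending on the genus, whereas ours are uniform in the genus and include the range where \eqref{expdim} is small or negative.

We borrow several ideas. Lemma \ref{lem_vertical} and the moduli count in Proposition \ref{prop_bounded} follow Arbarello--Cornalba \cite{AC}. Lemma \ref{lem_systole} is the usual estimate from the theory of limit multiplicities \cite{DW}. Lemmas \ref{lem_algebraic} and \ref{lem_plucker} are variants of the jet counts used to prove algebraicity of leaves in \cite{Bo,BM,CP}. Foliations arising from Harder--Narasimhan filtrations are also a main tool in the work of Lehmann--Riedl--Tanimoto.

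\section{Reduction to isotropic families}\label{sec_iso}

We work over $\mathbb C$, and varieties are irreducible. Fix a very ample divisor $H$, embedding $X$ in $\bP^a$. A map $C\to X$ is \emph{$D$-degenerate} if its image lies in a member of $|DH|$. This is a closed condition in families. A variety of degree at most $D$ is cut out set-theoretically by forms of degree $D$, so a map into a proper subvariety of $X$ of degree at most $D$ is $D$-degenerate. The embeddings in our theorems will be given by $|DH|$ for large $D$.

Fix $g$, and let $T$ be a smooth variety carrying a family of smooth curves of genus $g$ whose Kodaira--Spencer map is everywhere an isomorphism. By the usual count of branch points, we may shrink $T$ so that
\begin{equation}\label{nocovers}
\text{no fibre has a morphism of degree $k$ with $2\leq k<g/2$ onto a curve.}
\end{equation}
A \emph{family of curves} will mean a smooth variety $B$ with a morphism to $T$. Its \emph{number of moduli} is the dimension of its image in $T$. We write $\pi\colon\cC_B\to B$ for the universal curve, $C_b$ for its fibres, and $K$ for its relative canonical bundle.

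Let $\cH\to T$ be the relative space of maps to $X$ of class $\beta$, and $\cH^{\mathrm{ob}}\subseteq\cH$ the closed subset of obstructed maps. To prove Theorems \ref{thm_petri} and \ref{thm_all}, we must show that each component of $\cH^{\mathrm{ob}}$ dominating $T$ consists of $D$-degenerate maps. For Theorem \ref{thm_fano} it is enough to treat those which are also components of $\cH$, because a proper closed subset of a component of $\cH$ contains no component of its general fibre over $T$.

Let $\cM$ be a dense open subset of a component of $\cH^{\mathrm{ob}}$ dominating $T$, with its reduced structure, and let $u\colon\cC_\cM\to X$ be the universal map. We assume $\beta\neq0$, since constant maps are degenerate. After shrinking, $\cM$ is smooth over $T$, and by Serre duality there is a section
$$\omega\in H^0(\cC_\cM,u^*\Omega_X\otimes K)$$
which is non-zero on every fibre. Shrinking further, it defines a morphism $v\colon\cC_\cM\to\bP(T^*X)$ to the bundle of lines in $T^*X$. We set
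$$\theta:=\omega\circ du\colon T_{\cC_\cM}\longrightarrow K.$$
This is the pullback of the contact form of $\bP(T^*X)$, followed by a map $v^*\cO(1)\to K$ which is non-zero on every fibre. The goal of this section is the following statement.

\begin{prop}\label{prop_iso}
There is an integer $g_0$ depending only on $r$ such that every $\cM$ as above contains a smooth locally closed subvariety $B$ with the following properties:
\begin{enumerate}
\item[(i)] The form $\theta$ pulls back to zero on $\cC_B$. In particular, $u(\cC_B)$ is not dense in $X$.
\item[(ii)] $\codim(B,\cM)\leq(4r+1)g+2r^2$.
\item[(iii)] If $g\geq g_0$, then $B$ has at least $3g/2$ moduli.
\end{enumerate}
\end{prop}

We begin with three lemmas.

\begin{lem}\label{lem_vertical}
The form $\theta$ vanishes on vectors tangent to the fibres of $\pi$.
\end{lem}

\begin{proof}
Let $b=[f\colon C\to X]\in\cM$. The map $df\colon T_C\to f^*T_X$ factors through $T_{\cC_\cM}|_C$. Hence the composition $T_b\cM\to H^1(T_C)\to H^1(f^*T_X)$ is zero. The first map is surjective, so the second is zero. Its Serre dual $H^0(f^*\Omega_X\otimes K_C)\to H^0(K_C^{\otimes2})$ sends $\omega$ to $\omega\circ df$.
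\end{proof}

\begin{lem}\label{lem_systole}
Let $C$ be a curve of genus $g\geq2$ whose hyperbolic injectivity radius is at least $R$. If $E$ is a vector bundle on $C$ with $\mu_{\max}(E)\leq g-1$, then
$$h^0(C,E)\leq\frac{(g-1)\rk E}{2\log\cosh(R/2)}.$$
\end{lem}

\begin{proof}
We may assume that $E$ is stable, of slope $k(g-1)$ with $k\leq1$. By the Narasimhan--Seshadri theorem \cite{Do}, $E$ has a Hermitian metric of constant central curvature. Uniformize $C$ by the unit disc, with the origin over a given point $p$. On the disc, the metric multiplied by $(1-|z|^2)^{-k}$ is flat. A section $s$ of $E$ is therefore given by a holomorphic vector function $F$ with $|s|^2=(1-|z|^2)^k|F|^2$. The disc $|z|<\tanh(R/2)$ embeds in $C$, and $|F|^2$ is subharmonic, so
$$\|s\|^2_{L^2}\geq|F(0)|^2\int_{|z|<\tanh(R/2)}\frac{4\,dx\,dy}{1-|z|^2}=8\pi\log\cosh(R/2)\cdot|s(p)|^2.$$
Evaluation at $p$ has rank at most $\rk E$. Hence an orthonormal basis $(s_i)$ of $H^0(E)$ satisfies $\sum_i|s_i(p)|^2\leq\rk E/(8\pi\log\cosh(R/2))$. Integrate over $C$, which has area $4\pi(g-1)$.
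\end{proof}

\begin{lem}\label{lem_algebraic}
Let $\cC_S\to S$ be a holomorphic family of smooth compact curves over a connected complex manifold. Let $v\colon\cC_S\to\bP^n$ be a holomorphic map of generic rank $y$, non-constant on the fibres. Then there is a connected locally closed submanifold $S'\subseteq S$ of codimension at most $\binom y2$ such that the Zariski closure of $v(\cC_{S'})$ has dimension equal to the generic rank of $v|_{\cC_{S'}}$.
\end{lem}

\begin{proof}
Choose $q\in\cC_S$ at which $v$ has rank $y$ and is immersive along the fibre. Near $q$, the map $v$ is a submersion onto a smooth germ $Y_q$ of dimension $y$. Its fibre through $q$ projects isomorphically onto a small connected submanifold $S_1\subseteq S$ of codimension $y-1$. If $v|_{\cC_{S_1}}$ has generic rank less than $y$, we conclude by induction on $y$.

Otherwise we claim that $S'=S$ works. Let $d$ be the degree of $v$ on the fibres, and let $P$ be a form of degree $m$ whose restriction to $Y_q$ vanishes to order greater than $md$ at $v(q)$. Then $v^*P$ vanishes to order greater than $md$ at a point of each curve over $S_1$, hence vanishes on $\cC_{S_1}$. Near a point where $v|_{\cC_{S_1}}$ has rank $y$, the manifolds $\cC_{S_1}$ and $\cC_S$ have the same image. Thus $v^*P=0$ on $\cC_S$. The Hilbert function of the Zariski closure of $v(\cC_S)$ is therefore at most $\binom{md+y}{y}$, and the closure has dimension $y$.
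\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_iso}]
By Lemma \ref{lem_vertical}, $\theta$ induces a map $h\colon T_\cM\to\pi_*K$ to a bundle of rank $g$. We shrink $\cM$ so that $\cU:=\ker h$ is a subbundle. We are looking for large subvarieties tangent to $\cU$. The failure of $\cU$ to be integrable is measured by the skew form
$$\gamma\colon{\textstyle\bigwedge^2}\cU\longrightarrow\pi_*K,\qquad\gamma(\delta,\delta'):=h([\delta,\delta']).$$
For $p\in C_b$, let $\gamma_p$ be the form on $\cU_b$ obtained by evaluating at $p$. In local coordinates $x_1,\ldots,x_r$ pulled back from $X$ and a local trivialization of $K$, we have $\theta=\sum_k\omega_k\,dx_k$. If $\tilde\delta,\tilde\delta'$ are any lifts of $\delta,\delta'\in\cU_b$ to tangent vectors at $p$, Cartan's formula gives
\begin{equation}\label{cartan}
\gamma_p(\delta,\delta')=-d\theta(\tilde\delta,\tilde\delta')=-\sum_{k=1}^r(d\omega_k\wedge dx_k)(\tilde\delta,\tilde\delta').
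\end{equation}
In particular, $\gamma_p$ has rank at most $2r$.

Fix $R$ with $\log\cosh(R/2)=10r^2$. The largest systole of a hyperbolic surface of genus $g$ tends to infinity with $g$; see \cite{LiP} or \cite[Theorem 1.1]{KS}. Choose $g_0\geq18r^2$ such that curves of injectivity radius greater than $R$ exist in every genus $g\geq g_0$. Put $s:=\lfloor g/(10r)\rfloor$ if $g\geq g_0$, and $s:=2g$ otherwise. We claim that for $(b,p_1,\ldots,p_s)$ in a dense Zariski open subset of the $s$-fold fibre power of $\cC_\cM$,
\begin{equation}\label{isotropic}
\text{$\gamma$ vanishes identically on $\textstyle\bigcap_{i=1}^s\ker\gamma_{p_i}\subseteq\cU_b$.}
\end{equation}

If $s=2g$ this is clear, since a non-zero differential has at most $2g-2$ zeros. Suppose $g\geq g_0$. Condition \eqref{isotropic} is constructible. The points $b$ for which $C_b$ has injectivity radius greater than $R$ form a non-empty analytic open subset of $\cM$, which is Zariski dense. So it suffices to prove \eqref{isotropic} for such a point $b$ and general $p_i\in C:=C_b$.

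Let $E$ be the image of the map $\cU_b\otimes\cO_C\to\cU_b^\vee\otimes K_C$ given by $\gamma$. It is a bundle of rank at most $2r$, and $\gamma$ descends to a form $E\otimes E\to K_C$. Let $E_+\subseteq E$ be the part of the Harder--Narasimhan filtration with slopes greater than $g-1$. All slopes of $E_+\otimes E_+$ exceed $2g-2$, so the form vanishes on $E_+$. On the other hand, Lemma \ref{lem_systole} gives $h^0(E/E_+)\leq s$. A vector $\delta\in\bigcap_i\ker\gamma_{p_i}$ defines a section of $E$ vanishing at the $s$ general points $p_i$. Its image in $E/E_+$ is then zero, so it is a section of $E_+$. This proves \eqref{isotropic}.

Now choose holomorphic sections $p_1,\ldots,p_s$ of $\pi$ over a small analytic open subset of $\cM$, along which \eqref{isotropic} holds. Pulling back the local functions $x_k,\omega_k$ by these sections gives a holomorphic map $\Psi$ to $\mathbb C^{2rs}$. On a smaller open set, $\cU':=\cU\cap\ker d\Psi$ is a subbundle of $T_\cM$ of corank at most $g+2rs$. Taking $\tilde\delta=dp_i(\delta)$ in \eqref{cartan}, we see that $\cU'\subseteq\ker\gamma_{p_i}$ for each $i$. Thus $\gamma$ vanishes on $\cU'$. The bracket of two sections of $\cU'$ therefore lies in $\cU$, and it also lies in $\ker d\Psi$. By the Frobenius theorem, $\cU'$ is integrable. Let $S$ be a local leaf. Then $\theta$ pulls back to zero on $\cC_S$.

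Apply Lemma \ref{lem_algebraic} to $v|_{\cC_S}$, which has rank less than $2r$. We obtain $S'\subseteq S$ of codimension at most $2r^2$, such that $v(\cC_{S'})$ contains an analytic open subset of the smooth locus of its Zariski closure $\Lambda$. The contact form vanishes on this open subset, hence on the whole smooth locus of $\Lambda$. Let $B$ be the smooth locus of the Zariski closure of $S'$. Then $v$ maps $\cC_B$ dominantly to $\Lambda$, so $\theta$ vanishes on $\cC_B$. As $\omega\neq0$, the differential of $u|_{\cC_B}$ is not surjective, and (i) holds.

Finally, $\codim B\leq g+2rs+2r^2$, which gives (ii). If $g\geq g_0$, this bound is at most $4g/3$, so $B$ has at least $3g-3-4g/3\geq3g/2$ moduli.
\end{proof}

From now on $g_0$ is fixed. We call a family of curves \emph{large} if either $g<g_0$ or it has at least $3g/2$ moduli.

\section{Bounding the subvarieties swept out by general curves}\label{sec_bound}

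Let $Y$ be a smooth projective variety, and $\alpha$ the class of a family of curves dominating $Y$. We define the degree of a torsion-free sheaf $F$ as $c_1(F)\cdot\alpha$. Effective divisors have non-negative degree. Harder--Narasimhan filtrations exist for the resulting slope, and $\mu_{\max}$ and $\mu_{\min}$ are additive on reflexive tensor products \cite{GKP}. A \emph{foliation} is a saturated subsheaf of $T_Y$ closed under the Lie bracket. We write $V_m$ for the space of forms of degree $m$ on the projective space under consideration.

The following lemma is a Pl\"ucker formula along the leaves of a foliation.

\begin{lem}\label{lem_plucker}
Let $F\subseteq T_Y$ be a foliation all of whose slopes are at least $\mu>0$. Let $\Phi\colon Y\to\bP^n$ be a morphism, $d:=\deg\Phi^*\cO(1)$, and $e$ the generic rank of $d\Phi|_F$. For very general $y\in Y$, let $G(y)$ be the Zariski closure of the image of the leaf through $y$. Then
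$$\dim G(y)=e\qquad\text{and}\qquad\deg G(y)\leq2(2d/\mu)^e.$$
Moreover, for each $m$ there is a torsion-free quotient $W_m$ of $V_m\otimes\cO_Y$ whose very general fibre is $V_m/I(G(y))_m$, and $\deg W_m\leq md\cdot\rk W_m$.
\end{lem}

\begin{proof}
Outside a subset of codimension at least two, $F$ is a subbundle. There, let $K_j\subseteq V_m\otimes\cO_Y$ be the kernel of the map taking a form to its $(j-1)$-jet along the leaves, with $K_0:=V_m\otimes\cO_Y$. Taking leading terms gives injections
$$K_j/K_{j+1}\hookrightarrow\Phi^*\cO(m)\otimes\Sym^jF^\vee.$$
Extend the $K_j$ to saturated subsheaves on $Y$. This decreasing chain stabilizes, and we let $W_m$ be the quotient by its last term. At a very general point all the jet maps have their generic rank, so the fibre of $W_m$ is as stated. Put $k_j:=\rk K_j/K_{j+1}$. Since $W_m$ is globally generated,
$$0\leq\deg W_m\leq\sum_jk_j(md-j\mu).$$
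This proves the bound on $\deg W_m$. It also shows that the indices $j\leq2md/\mu$ account for at least half of $\sum k_j=\rk W_m$.

Near $y$, the map $\Phi$ sends the leaf submersively onto a smooth germ of dimension $e$. Hence $k_0+\cdots+k_J\leq\binom{J+e}{e}$ for all $J$. The Hilbert function of $G(y)$ is thus at most $2\binom{\lfloor2md/\mu\rfloor+e}{e}$, and we let $m\to\infty$.
\end{proof}

Let $\Gr_m$ be the disjoint union of the Grassmannians of quotients of $V_m$, placed in one projective space by the Pl\"ucker embeddings. For $z\in\Gr_m$, let $G_z$ be the common zero locus of the forms in the kernel of $z$, and set
$$\cI_m:=\{(x,z):x\in G_z\}.$$
If $G$ is a variety of degree at most $m$ and $z=V_m/I(G)_m$, then $G_z=G$.

\begin{rem}\label{rem_bezout}
Let $\cI$ be a closed subset of a product $\bP\times\bP'$ of projective spaces, and $S\subseteq\bP'$ a subvariety. By B\'ezout's theorem, each irreducible component of $\cI\cap(\bP\times S)$ projects to a subvariety of $\bP$ whose degree is bounded in terms of $\cI$ and $\deg S$.
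\end{rem}

\begin{prop}\label{prop_bounded}
Given $n$ and $A\geq1$, there is an integer $D$ with the following property. Let $B$ be a large family of curves of any genus $g$, and $u\colon\cC_B\to\bP^n$ a morphism of degree $d\leq A(g+1)$ on the fibres. Let $Z$ be the closure of its image. Then, for general $b$, the set $u(C_b)$ lies in a subvariety of $Z$ of degree at most $D$.
\end{prop}

\begin{proof}
If $d=0$, $g<g_0$ or $g\leq4n$, we take $u(C_b)$ itself. Otherwise let $Y\to Z$ be a resolution, and shrink $B$ so that $u$ lifts to $Y$. We measure slopes on $Y$ by the class of these curves.

Let $F\subseteq T_Y$ be the part of the Harder--Narasimhan filtration with slopes at least $g/(4n)$, and let $Q:=T_Y/F$. Then $\deg Q\leq g/4$. The map $\bigwedge^2F\to Q$ induced by the bracket vanishes for slope reasons, so $F$ is a foliation. Apply Lemma \ref{lem_plucker} to $Y\to\bP^n$, with $\mu=g/(4n)$. Since $d/\mu\leq8An$, the varieties $G(y)\subseteq Z$ have dimension $\rk F$ and degree at most an integer $m=m(n,A)$.

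The sheaf $W_m$ defines a rational map $\psi\colon Y\dashrightarrow\Gr_m$, with $G_{\psi(y)}=G(y)$ for very general $y$. This map is constant on leaves, and its fibre through $y$ maps into $G(y)$. As $Y\to Z$ is birational, $\ker d\psi=F$ generically. After shrinking $B$, the composition $\varphi:=\psi\circ u$ is a morphism. Its restriction $\varphi_b$ to $C_b$ satisfies
$$\deg\varphi_b\leq\deg W_m\leq A'g,\qquad A':=2Am\dim V_m.$$

We claim that, for general $b$, the map $\varphi_b$ is not birational onto a curve. Suppose it is, and write $C=C_b$ and $q=\rk Q$. Let $\cQ$ be the image of $d\varphi\colon T_{\cC_B}|_C\to\varphi_b^*T_{\Gr_m}$, a bundle of rank $q$. The natural map $\bigwedge^qT_{\cC_B}|_C\to(u^*\det Q)|_C$ is non-zero and factors through $\det\cQ$. Hence $\deg\cQ\leq g/4$. Let $\cN$ be the quotient of $\cQ$ by the saturation of $T_C$. It is globally generated by $T_bB$, and
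$$\deg\cN\leq g/4+2g-2.$$
If $\cN\neq0$, then $\rk\cN-1$ general sections span a trivial subbundle with quotient $\det\cN$. In all cases, therefore,
$$h^0(\cN)\leq n+\max\{g,\ \deg\cN-g+1\}\leq n+5g/4<3g/2.$$

On the other hand, consider the map $b\mapsto\varphi(C_b)$ from an open subset of $B$ to the Hilbert scheme of $\Gr_m$. The normal sheaf of an integral curve is torsion-free, so the differential of this map kills the kernel of $T_bB\to H^0(\cN)$. Its image thus has dimension at most $h^0(\cN)$. But $C_b$ is the normalization of $\varphi(C_b)$, so $B$ has fewer than $3g/2$ moduli. This contradiction proves the claim.

By \eqref{nocovers}, $\Gamma:=\varphi(C_b)$ is now a point or a curve of degree at most $2A'$. Choose a component of $\cI_m\cap(\bP^n\times\Gamma)$ containing the image of $C_b$ under $(u,\varphi)$. Its projection to $\bP^n$ contains $u(C_b)$ and has bounded degree, by Remark \ref{rem_bezout}. The condition $G_z\subseteq Z$ is constructible, so it holds on a dense open subset of the closure of $\psi(Y)$. For general $b$, the set $\Gamma$ meets this open subset. Hence the projection lies in $Z$.
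\end{proof}

All three theorems will follow from the next criterion, in which only the auxiliary map $\varphi$ is required to have small degree.

\begin{cor}\label{cor_criterion}
Given a closed subset $\cI\subseteq X\times\bP^n$ and $A\geq1$, there is an integer $D$ with the following property. Let $B$ be a large family of curves and $(u,\varphi)\colon\cC_B\to\cI$ a morphism such that:
\begin{enumerate}
\item[(a)] $\varphi$ has degree at most $A(g+1)$ on the fibres;
\item[(b)] the closure $Z$ of $\varphi(\cC_B)$ has a dense open subset $Z^\circ$ for which $\cI\cap(X\times Z^\circ)$ does not dominate $X$.
\end{enumerate}
Then $u|_{C_b}$ is $D$-degenerate for general $b$.
\end{cor}

\begin{proof}
By Proposition \ref{prop_bounded}, $\varphi(C_b)$ lies in a subvariety $S\subseteq Z$ of bounded degree. Choose a component of $\cI\cap(X\times S)$ containing the image of $C_b$. Since $\varphi(C_b)$ meets $Z^\circ$, the general point of this component lies over $Z^\circ$. Its projection is therefore a proper subvariety of $X$. It contains $u(C_b)$, and has bounded degree by Remark \ref{rem_bezout}.
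\end{proof}

In each application, $\cI$ and $A$ are taken from a finite list independent of $g$ and $\beta$, and we let $D$ be at least as large as the resulting constants. If the theorem in question failed, we could choose $\cM$ in \S\ref{sec_iso} to contain no $D$-degenerate map. It thus suffices to verify (a) and (b) for the family $B$ of Proposition \ref{prop_iso}, or for a family dominating it.

\subsection{Proof of Theorem \ref{thm_all}}

Take for $\cI\subseteq X\times\bP^a$ the diagonal of $X$, and $\varphi=u$. Then (a) is the hypothesis, and (b) is Proposition \ref{prop_iso}(i). \qed

\subsection{Proof of Theorem \ref{thm_petri}}

Suppose first that $X$ is toric, with character lattice $\mathsf M$, ray generators $v_\rho$ and boundary divisors $D_\rho$. Taking $D$ large, we may assume that all our maps meet the open torus. Pairing $\omega$ with the invariant vector fields, we regard it as an element of $\mathsf M\otimes H^0(\cC_B,K)$. The vector field $v_\rho$ vanishes along $D_\rho$, so $\omega(v_\rho)$ vanishes along $u^*D_\rho$. Hence $\omega(v_\rho)=0$ for every $\rho$ in
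$$J:=\{\rho:D_\rho\cdot\beta>2g-2\}.$$

For each subset $J$ of the rays, fix characters $x_1,\ldots,x_n$ forming a basis of the sublattice of $\mathsf M$ orthogonal to all $v_\rho$ with $\rho\in J$. Let $\cI\subseteq X\times\bP^n$ be the closure of the graph of the dominant rational map $(1:x_1:\cdots:x_n)$. After shrinking $B$, composing with $u$ gives a morphism $\varphi\colon\cC_B\to\bP^n$. The $x_i$ have zeros and poles only on divisors $D_\rho$ with $0\leq D_\rho\cdot\beta\leq2g-2$. This gives (a), with $A$ depending only on the fan. Moreover,
$$\theta=\sum_{i=1}^n\omega_i\cdot u^*\frac{dx_i}{x_i},$$
for sections $\omega_i$ of $K$ which are not all zero. Since $\theta=0$ on $\cC_B$, the map $\varphi$ is not dominant, and (b) follows.

\vskip 4pt

Now let $X=G/P$, with $G$ semisimple and Lie algebra $\mathfrak g$. We take $\cI=\bP(T^*X)\subseteq X\times\bP(\mathfrak g^\vee)$ and $(u,\varphi)=v$. On each fibre, $\varphi$ is defined by the non-zero linear map $\mathfrak g\to H^0(K_{C_b})$ given by $\omega$. It has degree at most $2g-2$, so (a) holds.

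Identify $\mathfrak g^\vee$ with $\mathfrak g$ by the Killing form. The image of $T^*X$ in $\mathfrak g$ is a finite union of nilpotent orbits. Hence we can choose a smooth $Z^\circ$ whose punctured affine cone $\widehat Z$ lies in one orbit $O$. For $\xi\in O$ we have $\xi\in[\mathfrak g,\xi]$, so $\xi$ is orthogonal to its centralizer. The rule $\lambda([w,\xi]):=\langle\xi,w\rangle$ therefore defines a $1$-form $\lambda$ on $O$.

We claim that on any subvariety $\Lambda\subseteq T^*X$ lying over $O$, the Liouville form $\eta$ agrees generically with the pullback of $\lambda$. We may replace $\Lambda$ by the closure of $G\cdot\Lambda$ over $O$, whose smooth locus meets $\Lambda$. The two forms agree on vectors tangent to $G$-orbits. It remains to see that $\eta$ vanishes on the fibre of $\Lambda$ over $\xi\in O$. Now $\xi$ is orthogonal to a Borel subalgebra, so at each point of this fibre it is conormal to the orbit of the corresponding Borel subgroup. There are finitely many such orbits in $X$, so each component of the fibre lies generically in one of them. This proves the claim.

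Applying the claim to the cone over $v(\cC_B)$, on which $\eta$ vanishes, gives $\lambda|_{\widehat Z}=0$. Applying it again, $\eta$ vanishes on every component of the preimage of $\widehat Z$ in $T^*X$. Such a component consists of non-zero covectors, so it cannot dominate $X$. This is (b). \qed

\section{Maps of large degree to varieties of Fano type}\label{sec_fano}

In this section $(X,\Delta)$ is klt, $L:=-(K_X+\Delta)$ is ample, and $k\Delta$ is integral. We construct the map $\varphi$ of Corollary \ref{cor_criterion} by replacing each point $f(p)$ with a subvariety of bounded degree passing through it.

We use weak positivity in the following form. Let $Y\to C$ be a fibration of a smooth projective variety over a smooth curve, with general fibre $G$, and let $\Xi$ be an effective $\bQ$-divisor on $Y$. If $(G,\Xi|_G)$ is klt and $K_G+\Xi|_G$ is $\bQ$-linearly equivalent to an effective divisor, then
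\begin{equation}\label{wp}
K_{Y/C}+\Xi\quad\text{is pseudo-effective.}
\end{equation}
This follows from \cite[Theorem 4.13]{Ca} or \cite[Theorem 1.1]{Fu}, on passing to a log resolution and discarding the vertical components of the boundary.

Let $C$ be any smooth curve of genus $g$, and $M$ a locally closed subvariety of the space of maps from $C$ to a projective variety. We write $M(p)$ for the closure of $\{f(p):f\in M\}$, where $p\in C$ is always taken general. If the target is $X\subseteq\bP^a$ and $\deg M(p)\leq m$, the rule $p\mapsto V_m/I(M(p))_m$ defines a morphism $\varphi_M\colon C\to\Gr_m$.

\begin{lem}\label{lem_height}
For each $m$ there are a proper closed subset $X_m\subset X$ and a constant $c_m\geq1$ with the following property. Let $M\subseteq\Mor_\beta(C,X)$ satisfy $\deg M(p)\leq m$ and $M(p)\not\subseteq X_m$. If $\dim M\geq-K_X\cdot\beta-t$ with $t\geq0$, then
$$\deg\varphi_M\leq c_m(t+g+1).$$
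\end{lem}

\begin{proof}
The subvarieties of $X$ of degree at most $m$ not contained in $\Supp\Delta$ form a bounded family. By noetherian induction, we can partition the corresponding part of the Hilbert scheme into finitely many smooth varieties $S$ with the following property. Over $S$ the universal family has a simultaneous resolution $\cG\to S$, with a map $\nu\colon\cG\to X$ such that $\nu^*\Delta$ has relatively simple normal crossing support. Let $X_m$ be the union of $\Supp\Delta$ and the closures of the images of those $\nu$ which are not dominant.

Suppose $\nu$ is dominant. Let $\Delta_S$ be obtained from $\nu^*\Delta$ by lowering to $1-1/k$ every coefficient which exceeds this value. We claim that on each fibre $G$ of $\cG\to S$,
\begin{equation}\label{adjoint}
H^0\bigl(G,k(K_G+\Delta_S+\nu^*L)\bigr)\neq0.
\end{equation}
Restrict the family to a general complete intersection in $S$ over which $\nu$ becomes generically finite, and let $R\geq0$ be the ramification divisor. As $(X,\Delta)$ is klt, the coefficients of $\nu^*\Delta-R$ are less than $1$; see \cite[Proposition 5.20]{KM}. They are multiples of $1/k$, so $\nu^*\Delta-R\leq\Delta_S$. Thus $R+\Delta_S-\nu^*\Delta$ is effective, and it restricts to $K_G+\Delta_S+\nu^*L$ on a general fibre. This proves \eqref{adjoint} for a dense set of fibres, hence for all of them by semicontinuity.

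By boundedness, there is a rational $\epsilon>0$ such that $(G,\Delta_S|_G+\epsilon\Theta_G)$ is klt for all these fibres $G$ and all divisors $\Theta_G$ cut on $G$ by forms of degree $m$. We also take $\epsilon$ small enough that $L-\epsilon mH$ is ample.

Now consider $M$. The general $M(p)$ belongs to a stratum $S$ with $\nu$ dominant. Pull back $\cG$ to an open subset of $C$, and compactify it to a smooth projective variety $Y$ with morphisms $\pi\colon Y\to C$ and $\nu\colon Y\to X$. Let $\Delta_Y\leq\nu^*\Delta$ be the closure of the pullback of $\Delta_S$.

Let $W$ be the pullback under $\varphi_M$ of the universal quotient bundle. It has degree $\deg\varphi_M$ and rank $w\leq\dim V_m$, and it embeds in $\pi_*\nu^*\cO_X(m)$. By Riemann--Roch, $W$ has an invertible subsheaf $\mathcal A$ with
$$\deg\mathcal A\geq\frac{\deg\varphi_M}{w}-g-1.$$
This gives an effective divisor $\Theta\sim m\nu^*H-\pi^*\mathcal A$, cut on the general fibre by a form of degree $m$. Choose a general effective $\bQ$-divisor $L'\sim_\bQ L-\epsilon mH$ with small coefficients, and put
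$$\Xi:=\Delta_Y+\epsilon\Theta+\nu^*L'\ \sim_\bQ\ \Delta_Y+\nu^*L-\epsilon\pi^*\mathcal A.$$
By \eqref{adjoint}, Bertini's theorem and the choice of $\epsilon$, we may apply \eqref{wp}. Since $\Delta_Y\leq\nu^*\Delta$, it follows that $K_{Y/C}-\nu^*K_X-\epsilon\pi^*\mathcal A$ is pseudo-effective.

The general members of $M$ lift to sections $\sigma$ of $\pi$ which dominate $Y$. Therefore
$$\epsilon\deg\mathcal A\leq K_{Y/C}\cdot\sigma-K_X\cdot\beta.$$
The tangent space of $M$ injects into $H^0(\sigma^*T_{Y/C})$ and generically generates this bundle. A generically generated bundle satisfies $h^0\leq\deg+\rk$, so $\dim M\leq-K_{Y/C}\cdot\sigma+r$. We conclude that $\epsilon\deg\mathcal A\leq t+r$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop_quotient}
For each $A>0$ there are constants $m$, $A'$ and a proper closed subset $X'\subset X$ with the following property. Let $M\subseteq\Mor_\beta(C,X)$ satisfy
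$$\dim M\geq-K_X\cdot\beta-A(g+1)\qquad\text{and}\qquad M(p)\not\subseteq X'.$$
Then a general $f\in M$ lies in a subvariety $M_f\subseteq M$ with $\deg M_f(p)\leq m$ and $\deg\varphi_{M_f}\leq A'(g+1)$.
\end{prop}

\begin{proof}
Given a rational map on $M$, write $M_f$ for the component of its fibre through a general point $f$. We call the map an \emph{$m$-quotient} if $\deg M_f(p)\leq m$. The identity is a $1$-quotient. We prove the following statement, where $n:=\dim\Gr_m$ and $m'$ depends only on $m$, $A$ and $X$.

\vskip 3pt
\emph{Suppose that $M(p)\not\subseteq X_m$ and that $M$ has an $m$-quotient. Then either $M$ has an $m$-quotient with fibres of codimension at most $2n^2(g+1)$, or it has an $m'$-quotient for which $\dim M_f(p)$ is strictly larger.}
\vskip 3pt

The second alternative can occur at most $r$ times in succession. We take for $X'$ the union of the finitely many sets $X_m$ involved. When the first alternative occurs, Lemma \ref{lem_height}, applied with the largest of these finitely many values of $m$, gives the proposition.

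To prove the statement, consider the rational map $f\mapsto\varphi_{M_f}$ from $M$ to $\Mor(C,\Gr_m)$. Its fibre through $f$ contains a dense open subset of $M_f$, and every $f'$ in this fibre satisfies $f'(p)\in M_f(p)$. It is thus an $m$-quotient with the same varieties $M_f(p)$, and we may assume it is the given one. Let $\overline M$ be the closure of its image, and $t:=\dim\overline M$. We may suppose $t>2n^2(g+1)$. By Lemma \ref{lem_height}, the maps in $\overline M$ have degree
$$d\leq c_m(A+2)t.$$

Choose general points $p_1,p_2,\ldots\in C$ and a general $\varphi\in\overline M$. Let $U_s\subseteq T_\varphi\overline M$ be the space of sections of $\varphi^*T_{\Gr_m}$ vanishing at $p_1,\ldots,p_s$. The numbers $e_s:=\dim U_s-\dim U_{s+1}$ are non-increasing, are at most $n$, and add up to $t$. Some positive value occurs at least $t/n^2$ times, so there are $s$ and $\ell\geq t/(2n^2)$ with
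$$e_s=e_{s+\ell}=:e>0.$$
Let $\overline M_s\subseteq\overline M$ be the component through $\varphi$ of the fibre of evaluation at $p_1,\ldots,p_s$. By generic smoothness its tangent space is $U_s$, and $\dim\overline M_s(p)=e$.

Let $Y\to C$ be a resolution of the subvariety of $C\times\Gr_m$ swept out by the graphs of the maps in $\overline M_s$. Let $F$ be the foliation by its fibres, and measure slopes by the class of the lifted graphs $\sigma$. Since $e_{s+\ell}=e=\rk F$, for general $\sigma$ the bundle $\sigma^*F$ is generically generated by sections vanishing at $\ell$ general points. If $Q$ is a torsion-free quotient of $F$ of rank $q$, wedging $q$ such sections gives a non-zero section of $\sigma^*\det Q$ with at least $q\ell$ zeros. Hence $\mu_{\min}(F)\geq\ell$, and Lemma \ref{lem_plucker} gives
$$\deg\overline M_s(p)\leq2(2d/\ell)^e\leq2\bigl(4n^2c_m(A+2)\bigr)^n.$$

Now compose $M\dashrightarrow\overline M$ with evaluation at $p_1,\ldots,p_s$. The component $M'_f$ of a general fibre is the closure of a union of varieties $M_{f'}$, and it dominates $\overline M_s$. So $M'_f(p)$ is the closure of the union of the varieties $G_z$, for general $z\in\overline M_s(p)$. Its degree is bounded by Remark \ref{rem_bezout}. As $e>0$, it contains infinitely many distinct varieties of the same dimension as $M_f(p)$, so its dimension is larger.
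\end{proof}

\subsection{Proof of Theorem \ref{thm_fano}}

Here $\cM$ is open in a component of $\cH$. By \cite[Theorem II.1.7]{Ko},
$$\dim\cM\geq\dim T-K_X\cdot\beta-r(g-1).$$
Let $B\subseteq\cM$ be given by Proposition \ref{prop_iso}, and let $Y\subsetneq X$ be the closure of $u(\cC_B)$. By part (ii) of that proposition, every component $M$ of a fibre of $B\to T$ has dimension at least $-K_X\cdot\beta-6r^2(g+1)$. Let $m$, $A'$ and $X'$ be given by Proposition \ref{prop_quotient} for $A=6r^2$. Taking $D$ large, we may assume that no map in $\cM$ has image in $X'$.

Consider the pairs $(b,\varphi)$, where $b\in B$ and $\varphi\colon C_b\to\Gr_m$ has degree at most $A'(g+1)$, such that
$$u(p)\in G_{\varphi(p)}\subseteq Y\qquad\text{for general }p\in C_b.$$
They form a constructible subset of a scheme of finite type over $B$. By Proposition \ref{prop_quotient}, this subset dominates $B$. It therefore contains a smooth variety $B'$ dominating $B$, which is again a large family of curves. It carries a morphism $(u,\varphi)\colon\cC_{B'}\to\cI_m\cap(X\times\Gr_m)$ satisfying condition (a) of Corollary \ref{cor_criterion}. The constructible condition $G_z\subseteq Y$ holds on a dense subset of the closure of $\varphi(\cC_{B'})$, hence on a dense open subset. This is condition (b), and the proof is complete. \qed

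\section{Applications and limitations}

\subsection{The Brill--Noether inequality and incidence conditions}\label{sec_apps}

Let $X$ be of Fano type, embedded in $\bP^N$ by $|DH|$ as in Theorem \ref{thm_fano}. Increasing $D$, we assume that $\Omega_X(DH)$ is globally generated.

\begin{cor}
If a general curve of genus $g$ has a non-degenerate map to $X$ of class $\beta$, then
$$-K_X\cdot\beta-r(g-1)-h^0(X,T_X)\geq0.$$
\end{cor}

\begin{proof}
The zero locus of a non-zero vector field lies in a member of $|DH|$. So $H^0(T_X)$ injects into $H^0(f^*T_X)$ when $f$ is non-degenerate. By Theorem \ref{thm_fano}, we may take $f$ unobstructed.
\end{proof}

For $X=\bP^r$, the left hand side is the Brill--Noether number $\rho(g,r,d)$.

We return to the problem of counting maps with prescribed values at $n$ points, that is, of finding the degree of
$$\tau\colon\cM_{g,n}(X,\beta)\longrightarrow\cM_{g,n}\times X^n$$
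when $2g-2+n>0$ and $-K_X\cdot\beta=r(n+g-1)$. Lian and Pandharipande \cite{LP} showed that the general fibre of $\tau$ is finite and reduced when $n\geq g+1$. For targets of Fano type, the dependence on the genus can be removed.

\begin{cor}
If $n\geq N+1$, the general fibre of $\tau$ is finite and reduced, in every genus.
\end{cor}

\begin{proof}
A map through $N+1$ general points of $X$ is non-degenerate. By Theorem \ref{thm_fano}, every component of the source which dominates the target is generically smooth, of the same dimension as the target. Now apply generic smoothness.
\end{proof}

\subsection{Targets which are not of Fano type}\label{sec_limits}

Let $X$ be the blow-up of $\bP^2$ at nine very general points. Applying Cremona transformations to the pencil of lines through one of the points produces conic bundle structures on $X$ whose smooth fibres $R$ have arbitrarily large $H$-degree. The normal bundle of $R$ is trivial. Hence, for $g\geq1$, every cover $f\colon C\to R$ is obstructed, since $H^1(f^*T_X)$ surjects onto $H^1(\cO_C)$. All deformations of $f$ still map into fibres of the conic bundle, so they are obstructed too. Once $H\cdot R>D\cdot H^2$, the curve $R$ lies in no member of $|DH|$. Thus Theorem \ref{thm_fano} fails for this rational surface in every embedding, and in Theorem \ref{thm_all} the integer $D$ must in general depend on $A$.

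\end{document}
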